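\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\A}{{\bf A}}
\newcommand{\C}{{\bf C}}
\newcommand{\F}{{\bf F}}
\newcommand{\R}{{\bf R}}
\newcommand{\PP}{{\bf P}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Fr}{\mathop{\rm Fr}\nolimits}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Embeddings of curves in affine three-space
over the algebraic closure of a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be the algebraic closure of a finite field.
We prove that any two closed embeddings of a smooth connected
affine curve in $\A^3_k$ differ by an automorphism of $\A^3_k$.
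In particular, every embedding of the affine line in $\A^3_k$
is rectifiable, so Abhyankar's conjecture that non-rectifiable
lines exist is false over $k$.
We construct an automorphism over $k(x)$ using primitive roots
in finite fields, and correct it to an automorphism over $k[x]$
by removing the prime factors of the Jacobian
one at a time, as in an argument of Kuroda.
\end{abstract}

\section{Introduction}\label{sect:intro}

For a field $k$, we write $\A^n$ for the affine $n$-space over $k$.
Two closed embeddings $\alpha ,\beta :C\to \A^n$ of an affine
variety $C$ are {\it equivalent} if $\beta =\phi \circ \alpha $
for some automorphism $\phi $ of $\A^n$.
A closed embedding of $\A^1$ is {\it rectifiable} if it is
equivalent to $t\mapsto (t,0,\ldots ,0)$.

For $n=2$, all closed embeddings of $\A^1$ are rectifiable in
characteristic zero by Abhyankar-Moh~\cite{AM} and
Suzuki~\cite{Suzuki}, while Segre and Nagata gave counterexamples
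in positive characteristic (cf.~\cite{Nagata}).
For $n\geq 4$ and $k$ infinite, any two closed embeddings of a
smooth affine curve are equivalent, by work of Jelonek, Kaliman,
Nori and Srinivas (cf.~\cite{Srinivas}).
This leaves the following problems.

\begin{problem}\label{prob:line}
Is every closed embedding $\A^1\to \A^3$ rectifiable?
\end{problem}

\begin{problem}\label{prob:curve}
Let $C$ be a smooth connected affine curve.
Are any two closed embeddings $C\to \A^3$ equivalent?
\end{problem}

In 1977, Abhyankar~\cite{Abhyankar} conjectured that
Problem~\ref{prob:line} has a negative answer, and proposed
embeddings of the form $(t^m,t^n,t^l+t)$ as counterexamples.
The question is a case of the Embedding Problem in Kraft's
list~\cite{Kraft}. Shastri~\cite{Shastri} answered it negatively
over $\R $ by means of knots. Special embeddings were rectified by
Craighero~\cite{Craighero}, Bhatwadekar-Roy~\cite{BR},
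Lewis~\cite{Lewis} and others. For recent approaches through
motivic homotopy theory, see Wendt-Wittich~\cite{WW} and
Frolov-Dorofeev~\cite{FD}; the latter paper records the problem
over $\C $ as open.
Concerning Problem~\ref{prob:curve}, Blanc-Furter-Poloni~\cite{BFP}
remarked that no curve with an affirmative answer was known.
It was recently shown in \cite{zero} that the answer over $\C $
is negative for every non-rational curve.

Our main result settles both problems over $\bar{\F}_p$,
for every prime $p$.

\begin{thm}\label{thm:main}
Let $C$ be a smooth connected affine curve over $\bar{\F}_p$.
Then, any two closed embeddings $C\to \A^3$ are equivalent.
\end{thm}

By the results quoted above, $\A^3$ cannot be replaced with $\A^2$,
and $\bar{\F}_p$ cannot be replaced with $\C $.
Theorem~\ref{thm:main} has the following immediate consequences.

\begin{cor}\label{cor:line}
Over $\bar{\F}_p$, every closed embedding $\A^1\to \A^3$ is
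rectifiable, and every automorphism of a smooth connected closed
curve in $\A^3$ extends to an automorphism of $\A^3$.
\end{cor}

We know of no field over which Problem~\ref{prob:line} had been
answered affirmatively before. Abhyankar's candidates are defined
over the prime field, so we also get the following.

\begin{cor}\label{cor:Abhyankar}
Let $l,m,n\geq 2$ be integers with $\gcd (m,n)=1$.
Then, $(t^m,t^n,t^l+t)$ is rectifiable over every algebraically
closed field of positive characteristic.
\end{cor}

Indeed, this map is finite, injective and unramified, and hence is
a closed embedding over $\bar{\F}_p$. We make no claim about
characteristic zero, or about embeddings with transcendental
coefficients.

One step of our proof, the passage from $k(x)$ to $k[x]$,
follows Kuroda~\cite[\S 4]{Kuroda}, which refines an
argument of Kraft-Russell~\cite{KR}. To diagonalize a group acting
on a polynomial ring in two variables over a PID, Kuroda first
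solves the problem over the field of fractions. He then reduces the
solution modulo a prime factor $\pi $ of its Jacobian, finds a
coordinate in the kernel, lifts it, and divides by $\pi $.
Repeating this makes the Jacobian a unit.

We regard a curve in $\A^3$ as a family of finite subsets of the
plane over the PID $k[x]$, and likewise correct a solution over $k(x)$.
The difficulty is that the corrections move the curve.
We overcome it by finding a solution over $k(x)$ whose Jacobian is
a power $\pi ^N$ of a single prime, with $N$ divisible by a
prescribed integer. For this, we make the double points of a plane
projection conjugate over a finite field, in such a way that $\pi $
is nearly a primitive root in their residue field.
This step is modeled on the use of Artin's conjecture to shorten the
Euclidean algorithm in rings of $S$-integers
(cf.~Cooke-Weinberger~\cite{CW} and Lenstra~\cite{Lenstra}).

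In Section~\ref{sect:triple}, we reduce Theorem~\ref{thm:main} to
embeddings which differ in one entry, and prove the descent lemma.
Section~\ref{sect:root} contains the result on primitive roots.
In Section~\ref{sect:double}, we apply it to the double points of a
pencil of projections. The proof is finished in
Section~\ref{sect:proof}.

\section{Generating triples}\label{sect:triple}

From now on, $k=\bar{\F}_p$, and $S$ is the coordinate ring of a
smooth connected affine curve $C$ over $k$. Points are $k$-points.
We call $(x,y,z)\in S^3$ a {\it generating triple} if $k[x,y,z]=S$.
Such triples correspond to closed embeddings $C\to \A^3$, and we
denote equivalence by $\sim $. The equivalence class is unchanged
by an invertible linear substitution, and by adding to one entry
a polynomial in the other two.

We say that $x\in S$ is {\it good} if $dx\neq 0$ and $x$ has a pole
at every point at infinity of $C$. Then, $S$ is a finite
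$k[x]$-module, and $x$ has finitely many critical values.
For a good $x$ and any $y\in S$, we set
$$
B(x,y):=\{ t\in k\mid y\text{ does not generate the $k$-algebra }
S/(x-t)S\} .
$$
Since $S/(x-t)S$ is a product of algebras of the form
$k[\epsilon ]/(\epsilon ^r)$, we have $t\notin B(x,y)$ if and only
if $y$ is injective on $x^{-1}(t)$ and $dy$ is nonzero at each point
of $x^{-1}(t)$ where $dx$ vanishes.

By Nakayama's lemma, $B(x,y)$ is the support of the $k[x]$-module
$S/k[x,y]$. We use the following consequences freely.
The set $B(x,y)$ is either $k$ or finite, and it is finite exactly
when $k[x,y]$ has finite codimension in $S$. In that case,
$\psi S\subset k[x,y]$ holds for some $\psi \in k[x]$ whose set of
roots is $B(x,y)$. If $B(x,y)\cap B(x,z)=\emptyset $, then
$(x,y,z)$ is a generating triple.

\begin{lem}\label{lem:general}
Let $x\in S$ be good, and $T\subset k$ a finite set.

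\noindent{\rm (i)} A general linear combination $f$ of the entries
of a generating triple is good, and satisfies
$B(x,f)\cap T=\emptyset $.

\noindent{\rm (ii)} If $(x,y,z)$ is a generating triple, then
$B(x,z+\lambda y)\cap T=\emptyset $ for all but finitely many
$\lambda \in k$.
\end{lem}
\begin{proof}
A generating triple separates points and tangent vectors, and one
of its entries has a pole at any given point at infinity.
So, in (i), each of the finitely many conditions on $f$ holds
outside a proper linear subspace. In (ii), $x$ is constant on each
fiber. Hence, $y$ and $z$ separate its points, and the tangent
vectors killed by $dx$. Each of the finitely many conditions then
excludes at most one $\lambda $.
\end{proof}

The following special case of Theorem~\ref{thm:main} is proved in
Section~\ref{sect:proof}.

\begin{thm}\label{thm:one}
Let $(x,y,z)$ and $(x,y,z')$ be generating triples. Assume that
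$x$ or $y$ is good, and that $k[x,y]$ has finite codimension in $S$.
Then, we have $(x,y,z)\sim (x,y,z')$.
\end{thm}

Theorem~\ref{thm:main} is deduced from it as follows. Take two
generating triples. By Lemma~\ref{lem:general} (i), a linear
substitution turns the first into $(x,y,z)$ with $x$ good and
$B(x,y)$ finite. Choose a general linear combination $z'$ of the
entries of the second, so that $z'$ is good and $B(x,z')$ is
disjoint from $B(x,y)\cup \{ 0\} $. Then, $B(x,z')$ is finite.
Choose another general linear combination $y'$, so that
$B(x,y')\cap B(x,z')=\emptyset $ and $0\notin B(z',y')$.
A linear substitution turns the second triple into $(x',y',z')$ for
some $x'$. Now,
$$
(x,y,z),\quad (x,y,z'),\quad (x,y',z'),\quad (x',y',z')
$$
are generating triples. Up to the order of the entries,
Theorem~\ref{thm:one} applies to any two consecutive ones.

Next, we prove the descent lemma, in the style of Kuroda's argument.
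Let $X,Y,Z$ be indeterminates, and set $R:=k[X]$.
The polynomial $H$ below is a coordinate of the type found by
Russell~\cite{Russell} and Sathaye~\cite{Sathaye}.
What matters for us is the form of the second coordinate.

\begin{lem}\label{lem:descent}
Let $\pi =X-c$ with $c\in k$, and let
$H=bY+\pi F+\pi ^NZ$, where $b\in k^*$, $F\in R[Y]$ and $N\geq 1$.
Then, there exists $G\in R[Y,Z]$ such that
$R[H,G]=R[Y,Z]$ and $\pi ^NG\in Y+R[H]$.
\end{lem}
\begin{proof}
A bar denotes reduction modulo $\pi $. We construct
$G_0,\ldots ,G_N\in R[Y,Z]$ with $\pi ^jG_j\in Y+R[H]$, starting
from $G_0:=Y$. Assume that $j<N$. Modulo $\pi ^N$, the polynomial
$H$ does not involve $Z$, and so neither does $\pi ^jG_j$.
Hence, $\bar{G}_j$ belongs to $k[Y]=k[\bar{H}]$.
Write $\bar{G}_j=Q(\bar{H})$, where $Q$ has coefficients in $k$.
Then, $G_{j+1}:=(G_j-Q(H))/\pi $ has the required property.

For each $j$, we have $k(X)[H,G_j]=k(X)[Y,Z]$, and the Jacobian
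determinant of $(H,G_j)$ with respect to $(Y,Z)$ is $-\pi ^{N-j}$.
By Keller's theorem \cite[Cor.~1.1.35]{Essen}, an endomorphism of
$R[Y,Z]$ which is invertible over $k(X)$ and has Jacobian
determinant in $R^*$ is invertible over $R$.
Therefore, we may take $G:=G_N$.
\end{proof}

\section{Primitive roots}\label{sect:root}

This section is independent of the previous one.
Let $\bar{\Gamma }$ be a smooth connected projective curve over
$k$, and $\tau :\bar{\Gamma }\to \PP^1$ a separable morphism of
degree $\delta $. We assume that $\tau $ is unramified over $0$,
and that its Galois closure has the full symmetric group
$\mathfrak{S}_{\delta }$ as its Galois group.

\begin{prop}\label{prop:root}
Let $g$ and $u$ be nonzero rational functions on $\bar{\Gamma }$.
Assume that the following hold outside $\tau ^{-1}(\infty )$:

\noindent{\rm (a)} $u$ has no zeros and no poles.

\noindent{\rm (b)} $g$ has no poles and exactly $m$ zeros, where
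$0<m<\delta $. These zeros are simple and lie in $\tau ^{-1}(0)$.

\noindent
Then, for each $e\geq 1$, there exist $t\in k^*$ and a positive
multiple $N$ of $e$ such that $\tau ^{-1}(t)$ consists of $\delta $
distinct points, $g$ is injective on $\tau ^{-1}(t)$, and $u=g^N$
on $\tau ^{-1}(t)$.
\end{prop}

We use Weil's estimates in the following form
(cf.~\cite[Sommes trig., \S \S 1 and 3]{Deligne}).
Let $U$ be a smooth geometrically connected affine curve over
$\F_q$, let $f$ be a morphism from $U$ to a torus ${\bf T}$ over
$\F_q$, and let $\chi $ be a character of ${\bf T}(\F_q)$.
The Lang covering of ${\bf T}$, pulled back by $f$ and pushed out by
$\chi $, is a tame cyclic covering of $U$.
If it is nontrivial over $k$, then
\begin{equation}\label{eq:Weil}
\Bigl| \sum _{P\in U(\F_q)}\chi (f(P))\Bigr|
\leq (2\gamma -2+\nu )\sqrt{q},
\end{equation}
where $\gamma $ is the genus of $U_k$, and $\nu $ is the number of
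its points at infinity. We also have
$|\# U(\F_q)-q|\leq 2\gamma \sqrt{q}+\nu +1$.

\begin{proof}[Proof of Proposition~$\ref{prop:root}$]
By (a) and (b), the norms of $u$ and $g$ to $k(\tau )$ are $c_1$
and $c_2\tau ^m$ for some $c_1,c_2\in k^*$.
Let $m'$ and $e'$ be the prime-to-$p$ parts of $m$ and $e$.
Choose a finite field $\F_{q_0}$ over which $\bar{\Gamma }$,
$\tau $, $g$ and $u$ are defined, such that $m'e'$ divides $q_0-1$,
and $c_1$ and $c_2$ are $m'e'$-th powers in $\F_{q_0}$.
Let $q$ be a large power of $q_0$, and set $L:=\F_{q^{\delta }}$.
We write $\Fr $ for the $q$-th power Frobenius map.
The implied constants below are independent of $q$ and $\chi $.

Let $U_k$ be the curve of tuples $(P_0,\ldots ,P_{\delta -1})$ of
distinct points which form a fiber $\tau ^{-1}(t)$ with $t\in k^*$.
It is connected, because the Galois group is
$\mathfrak{S}_{\delta }$. Let $U$ be its $\F_q$-form with Frobenius
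map
$$
(P_0,\ldots ,P_{\delta -1})\mapsto
(\Fr P_{\delta -1},\Fr P_0,\ldots ,\Fr P_{\delta -2}).
$$
Taking $P_0$ identifies $U(\F_q)$ with the set $\cP $ of points
$P\in \bar{\Gamma }(L)$ whose $\Fr $-orbit has $\delta $ elements
and equals $\tau ^{-1}(t)$ for some $t\in \F_q^*$.
Hence, we have $\# \cP =q+O(\sqrt{q})$.

For such $P$, the norms of $u(P)$ and $g(P)$ to $\F_q$ are $c_1$
and $c_2t^m$. If $r$ divides $q-1$, then the norm induces an
isomorphism $L^*/(L^*)^r\to \F_q^*/(\F_q^*)^r$. Thus, we get
\begin{equation}\label{eq:powers}
u(P)\in (L^*)^{m'e'}\quad \text{and}\quad g(P)\in (L^*)^{m'}.
\end{equation}

We claim that, for each character $\chi $ of $L^*$ with
$\chi ^{m'}\neq 1$,
\begin{equation}\label{eq:sum}
\sum _{P\in \cP }\chi (g(P))=O(\sqrt{q}).
\end{equation}
The functions $g_i:=g(P_i)$ define a morphism from $U$ to the Weil
restriction of ${\bf G}_m$ from $L$ to $\F_q$.
Over $k$, the pullback of the Lang covering is given by
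$g_i=s_{i-1}^q/s_i$, with indices modulo $\delta $.
Eliminating $s_0,\ldots ,s_{\delta -2}$, we obtain
$$
s_{\delta -1}^{q^{\delta }-1}
=h:=\prod _{i=0}^{\delta -1}g_i^{q^{\delta -1-i}}.
$$
So, if $\chi $ has order $r$, the associated covering of $U_k$ is
obtained by extracting an $r$-th root of $h$.

Suppose that this covering is trivial. Then, $r$ divides the order
of $h$ at each point of the smooth completion of $U_k$.
Since $\tau $ is unramified over $0$, the points over $0$ are the
orderings of $\tau ^{-1}(0)$. By (b), it follows that $r$ divides
$\sum _{j\in J}q^j$ for every $m$-element subset $J$ of
$\{ 0,\ldots ,\delta -1\} $.
Since $0<m<\delta $, there are two such subsets which differ only by
the exchange of $0$ and $1$. Hence, $q\equiv 1\pmod r$, and so $r$
divides $m$. As $r$ is prime to $p$, it divides $m'$, a
contradiction. Thus, (\ref{eq:sum}) follows from (\ref{eq:Weil}).

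Set $M:=(q^{\delta }-1)/m'$, and let $r$ be a divisor of $M$.
By (\ref{eq:powers}) and (\ref{eq:sum}), the number of $P\in \cP $
with $g(P)\in (L^*)^{m'r}$ is
$$
\frac{1}{m'r}\sum _{\chi ^{m'r}=1}\ \sum _{P\in \cP }\chi (g(P))
=\frac{\# \cP }{r}+O(\sqrt{q}).
$$
Let $\omega $ be the number of prime factors of $M$.
By inclusion and exclusion, the number of $P\in \cP $ for which
$g(P)$ generates the cyclic group $(L^*)^{m'}$ is
$$
\# \cP \prod _{\ell \mid M}\Bigl( 1-\frac{1}{\ell }\Bigr)
+O(2^{\omega }\sqrt{q}),
$$
where $\ell $ runs over primes. The product is at least
$2^{-\omega }$, and $2^{\omega }=O(q^{1/8})$ by the divisor bound.
Hence, such a point $P$ exists when $q$ is large.

Now, $g(P)^e$ generates $(L^*)^{m'e}=(L^*)^{m'e'}$.
By (\ref{eq:powers}), we have $u(P)=g(P)^N$ for some positive
multiple $N$ of $e$. Applying $\Fr $, we get the same equality on
the whole fiber through $P$. Finally, the order $M$ of $g(P)$
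exceeds $q^{\delta /2}$ when $q$ is large. Hence, $g(P)$ lies in no
proper subfield of $L$, and its $\delta $ conjugates are distinct.
\end{proof}

\section{Double points}\label{sect:double}

In this section, we fix $x,y,z,z'\in S$ with $x$ good, and a
nonempty finite set $T\subset k$, subject to two conditions:

\smallskip
\noindent (H1) $T$ contains $B(x,z)$, $B(x,z')$ and the critical
values of $x$, and is disjoint from $B(x,y)$.

\noindent (H2) The curve $\Gamma $ of unordered pairs $\{ P,P'\} $
of distinct points of $C$ with $x(P)=x(P')\notin T$ is nonempty and
irreducible.
\smallskip

\noindent
Our aim is the following proposition. It supplies the solution over
$k(x)$ to which Lemma~\ref{lem:descent} will be applied.

\begin{prop}\label{prop:pencil}
There exist $\psi \in k[x]$, $y'\in S$, $\pi =x-c$ with $c\in k$,
and $N\geq 1$ with the following properties:

\noindent{\rm (i)} $\psi S\subset k[x,z]\cap k[x,z']$ and
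$y'\in y+\psi S$.

\noindent{\rm (ii)} $\pi ^N-1\in \psi k[x]$.

\noindent{\rm (iii)} $z'=by'+\pi F(x,y')+\pi ^Nz$ for some
$b\in k^*$ and $F\in k[X,Y]$.
\end{prop}

If $x:C\to \A^1$ has degree $n$, then $x:\Gamma \to \A^1\sm T$ is
finite and \'etale of degree $m:=n(n-1)/2$.
Let $\bar{\Gamma }$ be the smooth completion of $\Gamma $.
The points of $\bar{\Gamma }\sm \Gamma $ lie over
$T\cup \{ \infty \} $, and we call them {\it boundary points}.
For $f\in S$, we define a function $\partial f$ on $\Gamma $ by
$$
\partial f(\{ P,P'\} ):=\frac{f(P)-f(P')}{z(P)-z(P')}.
$$
By (H1), $\partial f$ is regular, $u:=\partial z'$ has no zeros on
$\Gamma $, and $\partial y\neq 0$.
The map $\partial $ is $k[x]$-linear, and $\partial z=1$.

\begin{lem}\label{lem:member}
Let $y'\in S$ satisfy $B(x,y')\cap T=\emptyset $. Assume that the
zeros of $\partial y'$ on $\Gamma $ are simple, and that $x$ is
injective on the set of these zeros. Then, $k[x,y']$ is the set of
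$f\in S$ such that $\partial f$ vanishes at all these zeros.
\end{lem}
\begin{proof}
Both sets are $k[x]$-submodules of $S$, and the first is contained
in the second. We compare their completions at each $t\in k$.
If no zero lies over $t$, then $t\notin B(x,y')$, and both
completions equal that of $S$.
Otherwise, the completion of $S$ is $k[[x-t]]^n$.
Among the differences of the $n$ components of $y'$, one has order
one and the others are units. By the Vandermonde determinant, the
first module has colength one. So does the second.
\end{proof}

We now construct a family of candidates for $y'$.
Since $S$ is a finite $k[x]$-module, the functions
$\partial f/\partial y$ for $f\in S$ have poles of bounded order at
the boundary points over $T$. Hence, we may choose $\psi \in k[x]$
with set of roots $T$ such that
$\psi S\subset k[x,z]\cap k[x,z']$, and such that
$\psi \,\partial f/\partial y$ vanishes at these points for all
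$f\in S$. Fix $c\in k\sm T$, and put $\pi :=x-c$.
By the Chinese remainder theorem, there exist
$$
y_*\in (y+\psi S)\cap \pi S\quad \text{and}\quad
w\in \psi S\cap (z'+\pi S).
$$
By the Riemann-Roch theorem, there exists a finite-dimensional
subspace $V$ of $S$ which maps onto $S/I$ for every ideal $I$ of
colength at most $12$. Set $W:=k\times V$.
For a large integer $K$ and $\alpha =(a,v)\in W$, define
$$
y_{\alpha }:=y_*+\pi \psi x^Kz+aw+\pi \psi v.
$$
Then, we have
\begin{equation}\label{eq:congruence}
y_{\alpha }\in y+\psi S\quad \text{and}\quad
y_{\alpha }\in az'+\pi S.
\end{equation}

At a boundary point over $T$, the function
$\partial y_{\alpha }/\partial y$ takes the value $1$ by the choice
of $\psi $. At a boundary point over $\infty $, the function
$\partial y_{\alpha }/(\pi \psi x^K)$ takes the value $1$ for all
$\alpha $, provided $K$ is large. Therefore,
\begin{equation}\label{eq:boundary}
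\partial y_{\alpha }/\partial y_{\beta }=1
\text{ at every boundary point, for all }\alpha ,\beta \in W.
\end{equation}
Let $\D \subset W\times \Gamma $ be the divisor defined by
$\partial y_{\alpha }=0$. By (\ref{eq:boundary}), it is closed in
$W\times \bar{\Gamma }$, and so is finite and flat over $W$.
Its degree $\delta $ is minus the sum of the orders of
$\partial y_{\alpha }$ at the boundary points.
This grows with $K$, and we fix $K$ so large that $\delta >m$.

\begin{lem}\label{lem:monodromy}
The morphism $\D \to W$ is \'etale over an open set $W^{\circ }$
which meets the hyperplane $a=0$. Its monodromy group over
$W^{\circ }$ is $\mathfrak{S}_{\delta }$.
\end{lem}
\begin{proof}
Let $\Gamma ^*$ be the open subset $\pi \neq 0$ of $\Gamma $.
By (\ref{eq:congruence}), we have $\partial y_{\alpha }=au$ at the
$m$ points of $\Gamma \sm \Gamma ^*$.
Hence, all the zeros lie in $\Gamma ^*$ when $a\neq 0$.

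Let $E$ be an effective divisor on $\Gamma ^*$, supported at one or
two points, with multiplicities at most three.
We claim that $v\mapsto \pi \psi \,\partial v$ maps $V$ onto
${\mathcal O}_E$. In each pair in the support of $E$, select a point
of $C$ which does not belong to the other pair, if there is one.
We can prescribe $v$ modulo the cube of the maximal ideal at the
selected points, and make it vanish to order three at the remaining
points of the pairs. Since $C$ and $\Gamma $ are \'etale over the
$x$-line at these points, and $\pi \psi $ is a unit on $\Gamma ^*$,
the claim follows. Consequently, for each fixed $a$, the vanishing
of $\partial y_{\alpha }$ on $E$ defines an affine subspace of $V$
of codimension $\deg E$.

Take $E=2Q$, and let $Q$ vary in $\Gamma ^*$.
We see that, for each fixed $a$ and general $v$, the zeros in
$\Gamma ^*$ are simple. If $a=0$, then
$$
\partial y_{\alpha }/\pi
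=\partial (y_*/\pi )+\psi x^K+\psi \,\partial v.
$$
At each point of $\Gamma \sm \Gamma ^*$, this is a nonconstant
affine function of $v$. So, the zeros at these points are also
simple for general $v$. This proves the first assertion.

Next, take $E=Q_1+Q_2$ with $Q_1\neq Q_2$.
The triples $(\alpha ,Q_1,Q_2)$ for which $\partial y_{\alpha }$
vanishes on $E$ form a bundle of affine spaces over the complement
of the diagonal in $\Gamma ^*\times \Gamma ^*$.
This variety is irreducible by (H2).
Hence, the monodromy group is doubly transitive.

Finally, the pairs $(\alpha ,Q)$ for which $a\neq 0$ and $Q$ is a
multiple zero form a variety of dimension $\dim W-1$.
Taking $E=3Q$ and $E=2Q+2Q'$, we see that those for which $Q$ is a
triple zero, or another multiple zero exists, form a set of
dimension at most $\dim W-2$. Hence, some $\partial y_{\alpha }$ has
one double zero $Q\in \Gamma ^*$ and $\delta -2$ simple zeros.
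The scheme $\D $ is smooth at $(\alpha ,Q)$, since it is a bundle of
affine spaces over $\Gamma ^*$.
So, over the henselization of $W$ at $\alpha $, it splits into
$\delta -2$ sections and one integral scheme of degree two.
The latter is generically \'etale by the first assertion.
Thus, the monodromy group contains a transposition.
A doubly transitive group with this property is
$\mathfrak{S}_{\delta }$.
\end{proof}

We recall Bertini's irreducibility theorem, which holds in every
characteristic \cite[\S 6]{Jouanolou}: if a morphism from an
irreducible variety to a projective space has image of dimension
greater than $j$, then the inverse image of a general linear
subspace of codimension $j$ is irreducible.

\begin{proof}[Proof of Proposition~$\ref{prop:pencil}$]
By Lemma~\ref{lem:monodromy}, the covering of $W^{\circ }$ formed by
the orderings of the fibers of $\D $ is irreducible.
By Bertini's theorem, it remains irreducible over a general line in
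$W$. Such a line meets the hyperplane $a=0$ in one point, which
belongs to $W^{\circ }$. Parametrize the line as
$\alpha (t)=(t,v_0+tv_1)$, and write $y_{\alpha (t)}=f_0+tf_1$.

The restriction of $\D $ to the line is irreducible and of degree
$\delta >1$. Hence, $\partial f_0$ and $\partial f_1$ have no common
zero on $\Gamma $. Consider
$$
\tau :=-\partial f_0/\partial f_1:\bar{\Gamma }\to \PP^1.
$$
By (\ref{eq:boundary}), $\tau $ maps every boundary point to
$\infty $. For $t\in k$, its fiber over $t$ is the divisor of zeros
of $\partial y_{\alpha (t)}$ on $\Gamma $.
Thus, $\tau $ is separable of degree $\delta $, is unramified over
$0$, and has Galois group $\mathfrak{S}_{\delta }$.
The function $u$ is a unit on $\Gamma $.
The function $g:=\pi $ is regular on $\Gamma $, and has $m$ simple
zeros there. They lie in $\tau ^{-1}(0)$ by (\ref{eq:congruence}).

Since $c\notin T$, the class of $\pi $ in $k[x]/\psi k[x]$ is a
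unit. It lies in a finite subring, and so has finite order $e$.
Apply Proposition~\ref{prop:root} with this $e$ to get $t$ and $N$,
and set $y':=y_{\alpha (t)}$. Then, (i) and (ii) hold.

It remains to check (iii). By (\ref{eq:congruence}), we have
$y'\in tz'+\pi S$, so we may write
$$
z'-t^{-1}y'-\pi ^Nz=\pi f\quad \text{with}\quad f\in S.
$$
At each zero of $\partial y'$ on $\Gamma $, we have $\pi \neq 0$ and
$\pi \,\partial f=u-\pi ^N=0$.
These zeros are simple, and $x$ is injective on them.
Moreover, $B(x,y')\cap T=\emptyset $ holds by (H1), because
$y'\in y+\psi S$. Therefore, $f$ belongs to $k[x,y']$ by
Lemma~\ref{lem:member}.
\end{proof}

\section{Proof of Theorem~\ref{thm:one}}\label{sect:proof}

We first replace the two triples with equivalent ones, still having
their first two entries in common, for which (H1) and (H2) hold.
By symmetry, we may assume that $y$ is good.
By Lemma~\ref{lem:general} (ii), after adding a suitable multiple of
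$x$ to $z$ and $z'$, we may assume that $B(y,z)$ and $B(y,z')$ are
finite. Then, there exists $0\neq f\in S$ with
$fS\subset k[y,z]\cap k[y,z']$.
Hence, we may replace $x$ with $x+fv$ in both triples, for any
$v\in S$.

Let $V'\subset S$ be the Riemann-Roch space of a divisor with large
multiplicity at every point at infinity. For general $v\in V'$, the
function $x+fv$ is good. It is also injective on a fixed reduced
fiber of $y$ on which $f$ has no zero, so $k[x+fv,y]$ has finite
codimension in $S$.

Consider the irreducible surface of ordered pairs $(P,P')$ of
distinct points of $C$ at which $f\neq 0$.
The functions $h(P)-h(P')$ for $h\in kx+fV'$ define a morphism from
this surface to a projective space. Its fibers are finite, since
$V'$ takes arbitrary values at any four points.
By Bertini's theorem, for general $v\in V'$, the curve
$(x+fv)(P)=(x+fv)(P')$ on the surface is nonempty and irreducible.
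Replace $x$ with such an $x+fv$. Then, $x$ is good, $B(x,y)$ is
finite, and (H2) holds for each finite set $T$ containing the
critical values of $x$. We do not change $x$ again.

By Lemma~\ref{lem:general} (ii), after adding a suitable multiple of
$y$ to $z$ and $z'$, we may assume that
$B_0:=B(x,z)\cup B(x,z')$ is disjoint from $B(x,y)\cup \{ 0\} $.
In particular, $B_0$ is finite.
Take a nonempty finite set $T$ containing $B_0$ and the critical
values of $x$. Take $\psi _0\in k[x]$ with set of roots $B_0$ such
that $\psi _0S\subset k[x,z]\cap k[x,z']$.
By adding an element of $\psi _0S$ to $y$ in both triples, we can
arrange that $y\equiv z$ modulo $x-t$ for each $t\in T\sm B_0$.
This does not change $y$ modulo $x-t$ for $t\in B_0$.
Thus, $T$ is disjoint from $B(x,y)$, and (H1) holds.

Now, take $\psi $, $y'$, $\pi $, $N$, $b$ and $F$ as in
Proposition~\ref{prop:pencil}. By (i), we have
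$$
(x,y,z)\sim (x,y',z)\quad \text{and}\quad (x,y,z')\sim (x,y',z').
$$
Apply Lemma~\ref{lem:descent} to $H:=bY+(X-c)F+(X-c)^NZ$.
We obtain an automorphism $(X,G,H)$ of $\A^3$.
By (iii), it carries $(x,y',z)$ to $(x,y'',z')$, where
$y'':=G(x,y',z)$ satisfies $\pi ^Ny''\in y'+k[x,z']$.
By (i) and (ii), $(\pi ^N-1)y''$ belongs to $\psi S\subset k[x,z']$.
Hence, we get $y''\in y'+k[x,z']$. Therefore,
$$
(x,y,z)\sim (x,y',z)\sim (x,y'',z')\sim (x,y',z')\sim (x,y,z').
$$
This proves Theorem~\ref{thm:one}, and with it
Theorem~\ref{thm:main}.

\medskip

Remark:
In \cite{Kuroda}, each correction commutes with the given group, so
the corrected automorphism still solves the problem.
Here, the $N$ corrections together divide $y'$ by $\pi ^N$, up to
$k[x,z']$. This is harmless only because $\pi ^N\equiv 1$ modulo
$\psi $. The hypothesis $k=\bar{\F}_p$ is used at two places: to
know that $\pi $ has finite order modulo $\psi $, and in
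Proposition~\ref{prop:root}, where a single exponent $N$ satisfies
the $\delta $ equations $u=\pi ^N$ at once.

\end{document}
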